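# The sharp resonance gap for star-shaped obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal resonance-free strip for star-shaped obstacles in $\mathbb R^n$ for all $n\ge3$, and in odd-dimensional hyperbolic space. This extends Ralston's 1978 bound to even dimensions, shows that it is optimal in every dimension $n\geq 3$, and proves a conjecture of Hintz and Zworski in a sharper form. A second conjecture of theirs, that the ball is the unique extremal obstacle, is proved for convex obstacles and disproved in general. The main tool is a sign inequality for the spherical Dirichlet-to-Neumann map at complex wavenumbers in the nonphysical half-plane.

## 1. Introduction

Let $X$ be $\mathbb R^n$ (the case $\kappa=0$) or hyperbolic $n$-space of curvature $-\kappa^2$, with $n\ge3$. In polar coordinates the metric is $dr^2+S(r)^2d\theta^2$. Here
$$S(r)=\kappa^{-1}\sinh\kappa r,\qquad h(r):=S'/S=\kappa\coth\kappa r ,$$
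with $S=r$ and $h=1/r$ if $\kappa=0$. Note that $h'=-S^{-2}=\kappa^2-h^2$ and $Sh\ge1$. We write $\mathbb B(x,\rho)$ for closed balls.

An *obstacle* $\mathcal O$ is the closure of a bounded open set with smooth boundary. It is *star-shaped about* an interior point $o$ if it contains the segment from $o$ to each of its points. Let $H$ be $-\Delta-\kappa^2(n-1)^2/4$ on $X\setminus\mathcal O$ with Dirichlet conditions. *Resonances* are the poles of the continuation of $(H-\lambda^2)^{-1}$ from $\operatorname{Im}\lambda>0$; see [DZ, HZ1]. If $\kappa=0$ and $n$ is even, we continue to the plane cut along the negative imaginary axis, including both edges: $-\pi/2\le\arg\lambda\le3\pi/2$. Put
$$\operatorname{gap}(\mathcal O)=\inf\{|\operatorname{Im}\lambda|:\lambda\text{ a resonance}\}.$$

### Previous results

Let $\mathcal O\subset\mathbb B(o,\rho)$ be star-shaped about $o$. The best results I know of are these.

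* Improving on Morawetz [Mo], Ralston [Ra] proved $\operatorname{gap}\ge1/\rho$ in $\mathbb R^n$ for **odd** $n$. The ball attains this for $n=3,5$.
* In hyperbolic space, Hintz and Zworski [HZ1] proved $\operatorname{gap}\ge\kappa/2$. For odd $n$ they also proved $\operatorname{gap}\ge\mu/\rho$ with a universal $\mu>0$, under a mild condition on the boundary. They conjectured that $\mu=1$.
* In [HZ2] they conjectured that a nontrapping obstacle $\mathcal O\subset\mathbb B(0,1)\subset\mathbb R^3$ with gap $1$ must be the unit ball. They proved a perturbative version, and wrote that the convex case "would already be interesting".

### New results

**Theorem 1.** *Suppose that $\kappa=0$ or that $n$ is odd. If $\mathcal O\subset\mathbb B(o,\rho)$ is star-shaped about $o$, then every resonance satisfies*
$$\operatorname{Im}\lambda\le-h(\rho).$$
*Equality holds if and only if $n\in\{3,5\}$, $\mathcal O=\mathbb B(o,\rho)$ and $\lambda=-ih(\rho)$.*

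Since $\kappa\coth\kappa\rho>1/\rho$, this proves the conjecture $\mu=1$.

**Theorem 2.** *For $\kappa>0$ and every $n\ge3$, all resonances of a star-shaped obstacle satisfy $\operatorname{Im}\lambda<-\kappa$. The constant $\kappa$ is optimal.*

**Theorem 3.** *Suppose that $\kappa=0$ or that $n$ is odd. Let $0<d=\operatorname{dist}(o,x_0)<\rho$ and $\varepsilon>0$. There is an obstacle $\mathcal O\subset\mathbb B(x_0,\rho)$, bounded by a smooth radial graph about $o$, with*
$$\operatorname{gap}(\mathcal O)\le h(\rho+d)+\varepsilon .$$

Since $\mathbb B(x_0,\rho)\subset\mathbb B(o,\rho+d)$, Theorem 1 is optimal in every dimension that it covers.

Theorem 3 also shows that the ball must be centred at the star centre. This is assumed in the proof in [HZ1], but Ralston's bound is quoted there with an arbitrary centre, and in [HZ2] as $2/\operatorname{diam}\mathcal O$. Letting $d\to\rho$ shows that the optimal Euclidean bounds of those two forms are $1/(2\rho)$ and $1/\operatorname{diam}\mathcal O$.

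**Corollary 4.** *The uniqueness conjecture of [HZ2] is true for convex obstacles. It is false for nontrapping obstacles, even star-shaped ones.*

Dimension two is not treated. In even-dimensional hyperbolic space I prove only Theorem 2.

### Method

The starting point is the work of Gräßle and Sauter [GS]. They truncate the exterior problem at a sphere and prove that the Dirichlet-to-Neumann (DtN) coefficients have definite signs at *complex* wavenumbers, uniformly in the angular momentum and the dimension. Their inequalities hold in the physical half-plane and fail in the half-plane containing the resonances.

Section 4 proves a substitute on the line $\operatorname{Im}\lambda=-h(R)$, where $R$ is the radius of the sphere. Section 3 shows that a star-shaped obstacle forces the opposite sign. That argument combines a Morawetz-type quantity with a nonlocal one built from the inverse of the angular operator.

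## 2. Reduction to a sphere

Put $s=-i\lambda=\sigma+i\tau$, so that $\sigma=\operatorname{Im}\lambda$, and write $\mathcal R(s)=(H+s^2)^{-1}$. Star-shaped obstacles have no resonances with $\sigma\ge0$ ([DZ, Ch. 4], [HZ1, Thm. 1]). By conjugation we may assume $\tau\ge0$.

For $w=S^{(n-1)/2}u$, the equation $(H+s^2)u=0$ becomes
$$w''=(s^2+S^{-2}Q_0)w,\qquad Q_0=-\Delta_\theta+\tfrac14(n-1)(n-3)\ge0. \tag{1}$$
On spherical harmonics of degree $\ell$, $Q_0$ equals $q_0=L(L+1)$, where $L=\ell+\frac{n-3}2$. We call the coefficients of $w$ in an orthonormal basis of harmonics its *modes*. For $\sigma>0$ the decaying solution of the mode equation is
$$\Phi_L=\sqrt r\,K_{L+1/2}(sr)\quad(\kappa=0),\qquad 
\Phi_L=e^{-sr}\,{}_2F_1\Big(-L,L+1;1+\frac s\kappa;\frac{-1}{e^{2\kappa r}-1}\Big)\quad(\kappa>0).$$
We continue $\Phi_L$ meromorphically in $s$. At a pole, $\Phi_L$ means the leading Laurent coefficient.

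**Lemma 5.** *Let $s$ be a resonance of a star-shaped $\mathcal O\subset\mathbb B(o,\rho)$. Then (1) has a solution outside $\mathcal O$, vanishing on $\partial\mathcal O$, whose modes are multiples of $\Phi_L$ for $r>\rho$. Some mode with $L>0$ is nonzero there.*

*Proof.* Choose a compactly supported $F$ such that $\mathcal R(t)F$ has a pole at $t=s$, and take the leading Laurent coefficient. For large $r$ and $\operatorname{Re}t>0$, each mode has zero Wronskian with $\Phi_L$. This persists under continuation, and at $t=s$ it extends to all $r>\rho$.

If all modes with $L>0$ vanish, then $w=ce^{-sr}$ for $r>\rho$. By analyticity this holds throughout the exterior, and the boundary condition gives $c=0$, a contradiction. ∎

Extend $w$ by zero to $\mathcal O$. With inner products in $L^2(\mathbb S^{n-1})$, linear in the first slot, define
$$v=w/S,\qquad \chi=S(w'+sw),$$
$$C+iI=\langle v,\chi\rangle,\qquad P=\langle Q_0^{-1}\chi,\chi\rangle,\qquad E=\tau^2P+\tau I,$$
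where $C$ and $I$ are real. For $r>\rho$ the mode $L=0$ of $\chi$ vanishes, so $P$ is defined also when $n=3$. Values at $r=\rho$ are limits from outside, with $v\in H^{1/2}$ and $\chi\in H^{-1/2}$. Each of $C,I,P,E$ is the sum of the contributions of the modes.

## 3. The interior inequality

**Proposition 6.** *Let $w$ be as in Lemma 5 and let $R\ge\rho$. The following hold at $r=R$.*

*(a) If $\tau=0$, then $C\ge0$, with equality only if $w=0$ in $\mathbb B(o,R)$.*

*(b) If $-h(R)\le\sigma<0$, then $E\ge0$.*

*(c) If $\sigma=-h(R)$, then $E+\gamma C\ge0$, where $\gamma=1/(S(R)^2h(R))$.*

*Proof.* Green's formula gives
$$\langle w',w\rangle(R)=\int_0^R\big(\|w'\|^2+S^{-2}\langle Q_0w,w\rangle+s^2\|w\|^2\big)\,dr. \tag{2}$$
For real $s$ it follows that
$$C(R)=\int_0^R\big(\|w'+sw\|^2+S^{-2}\langle Q_0w,w\rangle\big)\,dr.$$
Since $w=0$ near $o$, this proves (a).

*Step 1: a smooth model.* Replace $Q_0$, both in (1) and in $P$, by
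$$Q(r)=Q_0+\epsilon+jW(r,\cdot),\qquad \epsilon,j>0,$$
where $W\ge0$ is smooth and $\partial_rW\le0$. Consider a smooth solution on $[r_0,R]\times\mathbb S^{n-1}$ with $w(r_0)=0$. Then
$$\chi'=(s+h)\chi+Qv,\qquad v'=-(s+h)v+S^{-2}\chi .$$
Put $a=\sigma+h$, $A=S^{-2}\|\chi\|^2$ and $B=\langle Qv,v\rangle$. Since $Q'\le0$ and $(Q^{-1})'\ge0$, differentiation gives $I'=-2\tau C$ and $P'\ge2aP+2C$, and then
$$E'\ge2a\tau^2P,\qquad C'=A+B+2\tau I,\qquad (A-B)'\ge2\sigma A+2aB. \tag{3}$$
In cases (b) and (c) we have $a\ge0$ on $[r_0,R]$. As $E(r_0)\ge0$, (b) follows for the model.

For (c), put $g=h(R)=-\sigma$ and
$$\alpha=\frac{\gamma}{2g}\big(1-e^{-2g(R-r)}\big),\qquad \mathcal F=\alpha(A-B)+(1-2\alpha)E+\gamma C .$$
Then $\alpha'=2g\alpha-\gamma\le0$. Since $\gamma\le g$, we have $1-2\alpha\ge e^{-2g(R-r)}$. Since $h\ge g$ on $(0,R]$,
$$a=\int_r^RS^{-2}\,dt\ \ge\ S(R)^{-2}\int_r^Re^{2g(R-t)}dt=\frac\gamma2\big(e^{2g(R-r)}-1\big).$$
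Therefore $a(1-2\alpha)\ge g\alpha$. Let
$$T=\|Q^{1/2}v+i\tau Q^{-1/2}\chi\|^2=B+2\tau I+\tau^2P .$$
Using (3) and $B+2E=T+\tau^2P$, we obtain
$$\mathcal F'\ge2a\alpha B+(\gamma-\alpha')T+2\big[a(1-2\alpha)-g\alpha\big]\tau^2P\ge0 .$$
At $r_0$ we have $B=C=I=0$, so $\mathcal F(r_0)\ge0$. Hence $(E+\gamma C)(R)=\mathcal F(R)\ge0$.

*Step 2: passage to the obstacle.* Choose $r_0$ with $\mathbb B(o,r_0)\subset\operatorname{int}\mathcal O$. Choose a smooth $W_0\ge0$ with $\{W_0>0\}=\operatorname{int}\mathcal O$, and put $W(r,\theta)=\int_r^\infty W_0(t,\theta)\,dt$. Star-shapedness gives $\{W>0\}=\operatorname{int}\mathcal O$.

Let $\mathfrak q$ be the sesquilinear form on the right of (2), integrated over $r_0<r<R+1$. The form $-\bar s\,\mathfrak q$ is coercive on $H^1_0$, and remains so when a nonnegative potential is added to $\mathfrak q$. So the model has a unique smooth solution $w_j$ with the same boundary values as $w$. Since $Ww=0$, the difference $e_j=w_j-w$ satisfies
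$$\mathfrak q(e_j,e_j)+\iint S^{-2}(\epsilon+jW)|e_j|^2=-\mathfrak q(w,e_j)-\epsilon\iint S^{-2}w\bar e_j .$$
Thus $e_j$ is bounded in $H^1$ as $j\to\infty$, and its weak limits vanish on $\mathcal O$. It follows that $\mathfrak q(w,e_j)\to0$ and $\limsup_j\|e_j\|_{H^1}=O(\epsilon)$.

Because $W=0$ for $r\ge R$, the Cauchy data of $w_j$ and $w$ at $R$ differ by $O(\epsilon)$ in $H^{1/2}\times H^{-1/2}$ for large $j$. The kernel of $Q_0$ therefore contributes $O(\epsilon^2)/\epsilon$ to $P$. Letting $j\to\infty$ and then $\epsilon\to0$ proves (b) and (c). ∎

## 4. The DtN map in the nonphysical half-plane

In this section either $L$ is an integer, or $\kappa=0$ and $L=\nu-\frac12$ with an integer $\nu\ge1$. Write the DtN coefficient as
$$\Phi_L'/\Phi_L=-(s+f_0).$$
In this notation, [GS, Thm. 4.1] gives $\operatorname{Re}(s+f_0)\ge0$ and $0<\operatorname{Im}(s+f_0)\le\tau$ when $\kappa=0$, $\sigma\ge0$ and $\tau>0$. To reach $\sigma<0$ we use the classical continued fraction for $f_0$.

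### 4.1 The continued fraction

Put $\mu_k=s+kh$ and $V_k=(q_0-k(k+1))/S^2$, and consider the Riccati equations
$$f_k'=f_k^2+2\mu_kf_k-V_k. \tag{4}$$
Write $D_k=2\mu_k+f_k$. If $f_{k+1}$ solves (4), then $D_{k+1}'=f_{k+1}D_{k+1}-V_k$. It follows that
$$f_k=V_k/D_{k+1} \tag{5}$$
solves (4) as well.

For integer $L$, start the recursion (5) with $f_L=0$. For $L=\nu-\frac12$, start with
$$f_\nu=-\partial_r\log W_{-\nu,\nu}(2sr)-\mu_\nu,$$
which solves (4) by Whittaker's equation. For $\sigma>0$ all these functions tend to $0$ as $r\to\infty$, so the recursion ends at the $f_0$ defined above. By continuation in $s$, a multiple of $\Phi_L$ with $L>0$ satisfies
$$q_0v=-D_1\chi,\qquad\text{and hence}\qquad C+iI=-D_1P, \tag{6}$$
wherever $f_1$ is finite.

**Lemma 7.** *Let $\kappa=0$, $L=\nu-\frac12$, $\tau>0$ and $\sigma r\ge-\nu$. Then $f_\nu$ is finite, and*
$$r\operatorname{Re}D_\nu>\sigma r+\nu-\tfrac12,\qquad \operatorname{Im}D_\nu>2\tau .$$

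*Proof.* Put $z=sr$, $m=z+\nu$, $y=z^{-1/2}W_{-\nu,\nu}(2z)$ and $\eta=-z\,dy/dz$. Then $(z\partial_z)^2y=m^2y$ and $rD_\nu=m-\frac12+\eta/y$.

Follow the path $\dot z=\bar mz=|z|^2+\nu z$. It stays in the region $\operatorname{Re}m\ge0$, $\operatorname{Im}z>0$. Its real part tends to $+\infty$ in finite time while its imaginary part stays bounded, so $y$ and $\eta$ decay exponentially in $z$. Along the path,
$$\frac d{dt}(\eta\bar y)=-m\big(|my|^2+|\eta|^2\big),\qquad 
\frac d{dt}\big(\eta\bar y-m|y|^2\big)=-m|\eta-my|^2-\bar mz|y|^2 .$$
Integrate, using $\operatorname{Im}(\bar mz)=\nu\operatorname{Im}z>0$. At the starting point we obtain $y\ne0$, $\operatorname{Re}(\eta/y)>0$ and $\operatorname{Im}(\eta/y)>\operatorname{Im}z$. ∎

### 4.2 The sign inequality

**Proposition 8.** *Let $L\ge1$, $\tau>0$ and $\sigma=-h(R)$. At $r=R$, $f_1$ is finite, $\operatorname{Re}f_1\ge0$, and*
$$\tau^2+\tau\operatorname{Im}f_1+\gamma\operatorname{Re}f_1>0, \tag{7}$$
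*with the same $\gamma$ as in Proposition 6.*

*Proof.* Put $g=-\sigma>\kappa$. Define $r_k$ by $kh(r_k)=g$, with $r_k=\infty$ if $k\kappa\ge g$. For finite $r_k$ put
$$\gamma_k=\frac{k}{S(r_k)^2h(r_k)}=g-\frac{k^2\kappa^2}g .$$
Thus $r_1=R$, $\gamma_1=\gamma$, and $\gamma_k$ is nonincreasing. We prove the following by downward induction on $k$, from $N=\lfloor L\rfloor$ to $1$.

1. For $r\le r_k$, $f_k$ is finite and $\operatorname{Re}f_k\ge0$.
2. For $r\le r_k$, $V_k\le\tau^2$ implies $|f_k|\le\tau$.
3. If $r_k<\infty$, then $Z_k:=\tau^2+\tau\operatorname{Im}f_k+\gamma_k\operatorname{Re}f_k$ is positive at $r_k$.

*Base case.* For integer $L$ we have $f_N=0$ and there is nothing to prove. Otherwise $N=\nu-1\ge1$. For $r\le r_N$, Lemma 7 gives $r\operatorname{Re}D_\nu>\frac12$ and $\operatorname{Im}D_\nu>2\tau$, so (5) yields statements 1 and 2. At $r=r_N$ we have $\gamma_N=N/r$ and $V_N=(N+\frac34)/r^2$. Hence
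$$|D_\nu|^2Z_N=\tau^2|D_\nu|^2-V_N\tau\operatorname{Im}D_\nu+V_N\gamma_N\operatorname{Re}D_\nu\ge-\frac{V_N^2}4+\frac{NV_N}{2r^2}>0 .$$

*Inductive step, statements 1 and 2.* Let $1\le k<N$, so that $V_k>0$. For $r<r_{k+1}$ we have $\operatorname{Re}D_{k+1}>0$. At a finite $r_{k+1}$, statement 3 reads
$$\tau\operatorname{Im}D_{k+1}+\gamma_{k+1}\operatorname{Re}D_{k+1}>\tau^2, \tag{8}$$
so $D_{k+1}\neq0$ there too. If $V_k\le\tau^2$, then $V_{k+1}\le\tau^2$, so $|f_{k+1}|\le\tau$ and $|D_{k+1}|\ge\tau$. By (5), statements 1 and 2 hold for $f_k$ on the larger range $r\le r_{k+1}$. Moreover $\operatorname{Re}f_k>0$ for $r<r_{k+1}$.

*Inductive step, statement 3.* Assume $r_k<\infty$, and write $f,V,Z$ for $f_k,V_k,Z_k$. If $V(r_k)\le\tau^2$, the last paragraph gives $Z(r_k)>0$. Otherwise let $b$ be the smaller of $r_{k+1}$ and the radius at which $V=\tau^2$. We claim that
$$Z(b)\ge\tau^2-V(b). \tag{9}$$
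If $V(b)=\tau^2$, this follows from statements 1 and 2. If $b=r_{k+1}$, write $1/D_{k+1}=x-iy$ with $x\ge0$. By (8), $\tau y+\gamma_{k+1}x\ge\tau^2y^2\ge2\tau y-1$. Hence $Z=\tau^2+V(\gamma_kx-\tau y)\ge\tau^2-V$, which proves (9).

On $[r_k,b]$ define
$$c=g-kh\ge0,\qquad \Omega=\exp\Big(2\int_{r_k}^rc\Big)\ge1,\qquad p=\exp\Big(-2\int_{r_k}^r\operatorname{Re}f\Big).$$
The function $p$ is decreasing. For $\phi=f+i\tau$, equation (4) gives
$$(p\Omega\phi)'=-p\Omega\big(|\phi|^2+V-\tau^2-2ic\tau\big).$$
Since $Z=\tau\operatorname{Im}\phi+\gamma_k\operatorname{Re}\phi$ and $\phi\not\equiv0$, integration yields
$$Z(r_k)>(p\Omega Z)(b)+\int_{r_k}^bp\,\Xi'\,dr,\qquad 
\Xi(r):=\int_{r_k}^r\Omega\big[\gamma_kV-\tau^2(\gamma_k+2c)\big]. \tag{10}$$

To estimate $\Xi$, we first show that
$$\Omega\le\gamma_kS^2h/k\quad\text{on }[r_k,b]. \tag{11}$$
Equality holds at $r_k$. The function $\xi=g/h$ takes values in $[k,k+1]$ and satisfies $0<\xi'=g/(Sh)^2\le g$. Therefore
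$$\Big(\log\frac{S^2h}{\Omega}\Big)'=2g\Big(\frac{k+1}\xi-1\Big)-\frac{\xi'}\xi\ \ge\ \Big(\frac{2k+1}\xi-2\Big)\xi' .$$
The integral of the right side from $r_k$ is $(2k+1)\log(\xi/k)-2(\xi-k)$. This is concave in $\xi$ and vanishes at $k$. It is positive at $k+1$, because $\log(1+1/k)>2/(2k+1)$. This proves (11).

Now put $J=\gamma_kS^2\int_{r_k}^r\Omega S^{-2}$. From $\Omega\ge1$, $h'=-S^{-2}$ and (11),
$$J\ge\gamma_kS^2c/k\ge\Omega c/h,\qquad\text{so}\qquad J'=2hJ+\gamma_k\Omega\ge\Omega(\gamma_k+2c).$$
Since $VS^2$ is constant, it follows that $\Xi\ge(V-\tau^2)J\ge0$ on $[r_k,b]$.

At $b$, either $V=\tau^2$, or $c=h$ and hence $J\ge\Omega$. In both cases $\Xi(b)\ge(V(b)-\tau^2)\Omega(b)$. Integrating by parts and using $p'\le0$, we get
$$\int_{r_k}^bp\,\Xi'\ge p(b)\Xi(b)\ge p(b)\Omega(b)\big(V(b)-\tau^2\big).$$
Together with (9) and (10), this gives $Z(r_k)>0$. ∎

### 4.3 The exceptional mode in dimension four

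**Lemma 9.** *Let $\kappa=0$, $L=\frac12$, $r=R=1$ and $s=-1+i\tau$ with $\tau\geq0$. If $\tau^2\ge\frac12$, then (7) holds. If $\tau^2<\frac12$, then $f_0$ is finite and $\operatorname{Re}f_0>-\frac12$.*

*Proof.* For $\tau>0$, Lemma 7 gives $\operatorname{Re}D_1>-\frac12$ and $\operatorname{Im}D_1>2\tau$. Here $\gamma=1$, so the left side of (7) exceeds $\tau^2-\frac12$. Also $f_0=3/(4D_1)$ is finite.

Put $G=f_0+\frac12+i\tau=sK_2(s)/K_1(s)$. It satisfies $s\,dG/ds=G^2-2G-s^2$. At $\tau=0$, the formula $K_\nu(e^{i\pi})=(-1)^\nu K_\nu(1)-i\pi I_\nu(1)$ [DLMF, §10.34] gives
$$\operatorname{Re}G=\frac{K_1K_2-\pi^2I_1I_2}{K_1^2+\pi^2I_1^2}\,(1)>0,$$
because $K_1(1)>0.6$, $K_2(1)>1.6$, $I_1(1)<0.57$ and $I_2(1)<0.14$.

Suppose that $\operatorname{Re}G$ has a first zero at some $\tau\in(0,2^{-1/2})$, and write $G=-iy$ there. Then
$$D_1=\frac34\cdot\frac{-\frac12+i(y+\tau)}{\frac14+(y+\tau)^2}.$$
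The two bounds on $D_1$ give $y+\tau>2^{-1/2}$ and $\tau(y+\tau)<\frac38$. In particular $y>0$ and $\tau y<2$. Hence
$$\frac d{d\tau}\operatorname{Re}G=\tau+\frac{y(2-\tau y)}{|s|^2}>0,$$
which is impossible at a first zero. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Suppose that $s$ is a resonance with $-\kappa\le\sigma<0$. Fix $R>\rho$, and consider any nonzero mode with $L>0$. The relations (3) apply to this single mode on $[R,\infty)$. They show that its $E$ is nondecreasing, and that its $C$ is nondecreasing when $\tau=0$.

If $s\neq-\kappa$, the hypergeometric formula gives $q_0v=-(2(s+\kappa)+o(1))\chi$ as $r\to\infty$. Thus
$$E=-(\tau^2+o(1))P,\qquad C=-(2(\sigma+\kappa)+o(1))P .$$
If $s=-\kappa$, the mode is asymptotic to a nonzero multiple of $e^{-\kappa r}$, and again $C<0$ for large $r$.

So every such mode has $E(R)<0$ if $\tau\ne0$, and $C(R)<0$ if $\tau=0$. Summing over the modes contradicts Proposition 6(b) or (a).

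For optimality, fix $L>0$. As $\rho\to\infty$, the function $(s+\kappa)e^{s\rho}\Phi_L(\rho,s)$ tends to $s+\kappa$ uniformly near $s=-\kappa$. By Hurwitz's theorem it has a zero $s_\rho\to-\kappa$. The solution $\Phi_L(r,s)/\Phi_L(\rho,s)$ of the exterior Dirichlet problem has a pole there, so $s_\rho$ is a resonance of $\mathbb B(o,\rho)$. ∎

**Proof of Theorem 1.** Let $s$ be a resonance with $\sigma\ge-h(\rho)$. We have $\sigma<-\kappa$, by Theorem 2 when $\kappa>0$. So $\sigma=-h(R)$ for some $R\ge\rho$. If $n$ is even, then $\kappa=0$ and we rescale so that $R=1$.

*Case 1: $n$ is odd and $\tau>0$, or $n$ is even and $\tau^2\ge\frac12$.* At $r=R$ we have $\mu_1=i\tau$. By (6), each nonzero mode with $L>0$ has $P>0$ and
$$E+\gamma C=-\big(\tau^2+\tau\operatorname{Im}f_1+\gamma\operatorname{Re}f_1\big)P .$$
This is negative by Proposition 8 and Lemma 9. Summing contradicts Proposition 6(c).

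*Case 2: $n$ is even and $\tau^2<\frac12$.* For $L\ge\frac32$ and $\tau>0$, Proposition 8 and (5) show that $f_0$ is finite at $r=1$ and $\operatorname{Re}f_0\ge0$. This extends to $\tau=0$ by continuity, since $K_\nu(e^{i\pi})\ne0$. With Lemma 9, we get $\operatorname{Re}f_0\ge-L$ for every mode. Hence
$$\operatorname{Re}\langle w',w\rangle(1)=\sum(1-\operatorname{Re}f_0)|w_L(1)|^2\le\sum(L+1)|w_L(1)|^2 .$$
On the other hand, $\operatorname{Re}s^2=1-\tau^2>0$, and
$$\int_0^1\Big(|w_L'|^2+\frac{q_0}{r^2}|w_L|^2\Big)dr=\int_0^1\Big|w_L'-\frac{L+1}rw_L\Big|^2dr+(L+1)|w_L(1)|^2 .$$
So (2) forces $w=0$ in the unit ball. As every $f_0$ is finite, all modes vanish outside it too, contradicting Lemma 5.

*Case 3: $n$ is odd and $\tau=0$.* At $r=R$ we have $\mu_1=0$, and $\mu_k>0$ for $k\ge2$. By (5), $f_1>0$ if $L\ge2$, while $f_1=0$ if $L=1$. By (6), each mode with $L>0$ contributes $-f_1P\le0$ to $C$.

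Proposition 6(a) now shows that $w=0$ in $\mathbb B(o,R)$ and that all modes with $L\ge2$ vanish. By unique continuation, $\mathcal O=\mathbb B(o,R)$, so $R=\rho$. By Lemma 5 the value $L=1$ must occur, so $n\in\{3,5\}$.

Conversely, $\Phi_1$ is a multiple of $e^{-sr}(s+h(r))$. So in these two dimensions the ball has the resonance $s=-h(\rho)$. ∎

## 6. Proof of Theorem 3

We drill a narrow cavity into the ball and fill it with a potential, which creates a high-frequency resonance. We then replace the potential by thin needles pointing at $o$.

In this section $(r,\theta)$ are polar coordinates about $x_0$, and $(r_o,\theta_o)$ are polar coordinates about $o$. Put $g=h(\rho+d)$. We may assume $\varepsilon<\min\{g,\,h(\rho)-g\}$.

### Step 1: the cavity

Let $\omega$ be large and put $\beta=(2g\omega^2)^{1/3}$. Let $\Sigma\subset\mathbb S^{n-1}$ be the open cap of radius $1/\beta$ about the direction pointing away from $o$. Put
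$$\mathcal C=(\rho/2,\rho)\times\Sigma,\qquad \mathcal O_0=\mathbb B(x_0,\rho)\setminus\big((\rho/2,\rho]\times\Sigma\big).$$
We call $\{\rho\}\times\Sigma$ the *mouth*. Once a ray from $o$ has entered $\mathcal C$, its coordinate $r$ increases and the angle between $\theta$ and the centre of $\Sigma$ does not increase. The ray therefore leaves through the mouth, so $\mathcal O_0$ is star-shaped about $o$.

Let $q=\omega^2S(\rho+d)^2$, and define
$$V=q/S(r_o)^2,\qquad U=q/S(r+d)^2 .$$
On $\mathcal C$ we have $r_o=r+d+O(\beta^{-2})$, so $V-U=O(\omega^{2/3})$.

Let $\mathcal H$ consist of the functions in $H^1(\mathcal C)$ that vanish on $\partial\mathcal C$ outside the mouth. Let $(\cdot,\cdot)$ and $\|\cdot\|_{\mathcal C}$ refer to $L^2(\mathcal C,dr\,d\theta)$. Let $\Psi=\psi(r)e(\theta)$ be the Dirichlet ground state of $-\partial_r^2+S^{-2}Q_0+U$ on $\mathcal C$, with $\psi$ and $e$ real and normalized, and let $\lambda_1^2$ be its eigenvalue. On $\mathcal H$ define
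$$\mathfrak a(w,\phi)=\int_{\rho/2}^\rho\big(\langle w',\phi'\rangle+S^{-2}\langle Q_0w,\phi\rangle+(U-\lambda_1^2)\langle w,\phi\rangle\big)dr,$$
$$\|w\|_*^2=\mathfrak a(w,w)+(\lambda_1^2-\omega^2+\beta^2)\|w\|_{\mathcal C}^2 .$$

Magnify $\mathcal C$ by the factor $\beta$, with $x=\beta(\rho-r)$. Subtract $\omega^2$ from the operator and divide by $\beta^2$. The resulting operators are uniformly elliptic, and their coefficients converge locally uniformly to those of $-\Delta+x$ on a half-cylinder. Their potentials are at least $x$, since $S^{-2}$ is convex.

Sequences of bounded energy are therefore precompact in $L^2$. By min–max, the eigenvalues and the ground state converge to those of the limit. The limiting ground state is simple. Its radial factor is $\operatorname{Ai}(x+a_1)/\operatorname{Ai}'(a_1)$, where $a_1$ is the first zero of $\operatorname{Ai}$. Thus
$$\lambda_1^2=\omega^2+O(\beta^2),\qquad \psi'(\rho)^2=(1+o(1))\,2g\omega^2. \tag{12}$$
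Moreover, for some $c_0>0$ and all large $\omega$,
$$\mathfrak a(w,w)+\omega^{5/6}\|w(\rho)\|^2\ge c_0\|w\|_*^2\qquad(w\in\mathcal H,\ w\perp\Psi). \tag{13}$$
Indeed, $\omega^{5/6}/\beta\to\infty$, so in the same compactness argument the limits vanish on the mouth. They are also orthogonal to the limiting ground state. This bounds the left side below by a positive multiple of $\beta^2\|w\|_{\mathcal C}^2$, which implies (13).

### Step 2: a resonance of the model

Let $\mathcal D$ be the disc of all $s=i\lambda_1+\zeta$ with $|\zeta+g|\le\varepsilon$. For large $\omega$, the coefficients $f_0$ at $r=\rho$ are holomorphic on $\mathcal D$ and satisfy
$$\operatorname{Re}f_0\ge-1,\qquad |f_0|\le c_1\sqrt{q_0}, \tag{14}$$
with $c_1$ independent of $L$ and $\omega$.

This is trivial for $L=0$, and follows from $|D_1|>2\tau$ for $L=\frac12$. For $L\ge1$, (5) and Lemma 7 show that $f_0$ is holomorphic with nonnegative real part in the quadrant $\sigma>-h(\rho)$, $\tau>0$. For $\sigma>0$, (3) shows that $A-B$ increases to $0$ along $\Phi_L$, so $|f_0|^2\le V_0$. Carathéodory's inequality on the disc with centre $1+i\lambda_1$ and radius $1+h(\rho)$ now gives (14).

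Let $f_0$ act on functions on the sphere mode by mode. On $\mathcal H$ define
$$\mathfrak b_s(w,\phi)=\mathfrak a(w,\phi)+\big((s^2+\lambda_1^2+V-U)w,\phi\big)+\langle(s+f_0)w(\rho),\phi(\rho)\rangle .$$
This is the form of the scattering problem with obstacle $\mathcal O_0$ and potential $V$ in $\mathcal C$, truncated by the DtN map. Uniformly on $\mathcal D$,
$$s^2+\lambda_1^2+V-U=2i\omega\zeta+o(\omega).$$
We also have the trace bound
$$\|Q_0^{1/4}w(\rho)\|^2\le2\|w'\|_{\mathcal C}\Big(\int\langle Q_0w,w\rangle\,dr\Big)^{1/2}=O(\|w\|_*^2).$$
By (13) and (14), for a small fixed $\delta>0$ and large $\omega$,
$$(\operatorname{Re}+\,\delta\operatorname{Im})\,\mathfrak b_s(w,w)\ge c_2\big(\|w\|_*^2+\omega\|w(\rho)\|^2\big)\qquad(w\perp\Psi). \tag{15}$$

By Lax–Milgram there is a unique $w_1\perp\Psi$, holomorphic in $s$, with $\mathfrak b_s(\Psi+w_1,\phi)=0$ for all $\phi\perp\Psi$. The form $\mathfrak b_s$ has a nontrivial kernel exactly when
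$$m(s):=\mathfrak b_s(\Psi+w_1,\Psi)=0 .$$

Since $\mathfrak a(\Psi,\phi)=\psi'(\rho)\langle e,\phi(\rho)\rangle$, (12) and (15) give $\|w_1\|_*=O(\omega^{1/2})$. Hence $\|w_1\|_{\mathcal C}=o(1)$.

Take for $\phi$ the projection of $(1-\beta(\rho-r))_+\,e$ onto $\Psi^\perp$. It has $\phi(\rho)=e$ and $\|\phi\|_*=O(\omega^{1/3})$. Testing with it gives
$$\psi'(\rho)+s\langle w_1(\rho),e\rangle=O(\omega^{5/6}).$$
Consequently
$$m(s)=2i\omega\zeta+\psi'(\rho)\langle w_1(\rho),e\rangle+o(\omega)=2i\omega(\zeta+g)+o(\omega).$$
Fix $\omega$ large. Then $\mathfrak b_s$ has trivial kernel for $s\in\partial\mathcal D$. By Rouché's theorem it has a kernel element $w_0\ne0$ at some interior point $s_0$.

### Step 3: replacing the potential by needles

We use the corrector method of Cioranescu and Murat [CM]. In the sphere of directions $\theta_o$, choose finitely many disjoint closed caps of radius less than $1/j$ whose union $G_j$ misses measure less than $1/j$.

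In each cap take the radial solution of $-\Delta p_j=q$ with $p_j=1$ and $\nabla p_j=0$ on the boundary. Since $n-1\ge2$, it decreases to $-\infty$ towards the centre. So it reaches $0$ on the boundary of a smaller concentric cap. Let $Z_j$ be the union of these smaller closed caps. Put $p_j=0$ on $Z_j$ and $p_j=1$ outside $G_j$.

Then $\int|\nabla p_j|^2=q\int_{G_j}p_j$ is bounded. Poincaré's inequality on each cap gives $p_j\to1$ in $L^2$, hence weakly in $H^1$. Choose $\epsilon_j>0$ so small that $\tilde p_j=(p_j-\epsilon_j)_+$ satisfies $\|\tilde p_j-p_j\|_{H^1}\to0$.

The compact set $\mathcal O_0\cup(\mathbb B(x_0,\rho)\cap\{\theta_o\in Z_j\})$ is star-shaped about $o$. Enlarge it to an obstacle $\mathcal O_j\subset\mathbb B(x_0,\rho)$, bounded by a smooth radial graph about $o$, with
$$\mathcal O_j\subset\{\operatorname{dist}(\cdot,\mathcal O_0)<1/j\}\cup\{p_j(\theta_o)<\epsilon_j\}.$$
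To do this, divide its radial function by that of the ball, take suprema over very small caps, and mollify.

Let $\mathfrak b_s^0$ be $\mathfrak b_s$ without the term $(Vw,\phi)$. Suppose that $w_j\rightharpoonup w$ in $\mathcal H$, that $w_j=0$ on $\mathcal O_j$, and that $s_j\to s$ in $\mathcal D$. Let $\phi$ be smooth and vanish near $\mathcal O_0$; such functions are dense in $\mathcal H$. Then $\tilde p_j\phi$ vanishes on $\mathcal O_j$ for large $j$, and we claim that
$$\mathfrak b^0_{s_j}(w_j,\tilde p_j\phi)\to\mathfrak b_s(w,\phi). \tag{16}$$

We may replace $\tilde p_j$ by $p_j$. The zeroth-order terms converge. So does the DtN term, because $p_j\phi\to\phi$ strongly in $H^{1/2}$ on the sphere $r=\rho$. For the gradient term, let $u_j,u,\varphi$ be $S^{-(n-1)/2}$ times $w_j,w,\bar\phi$. With the Riemannian volume on $\mathcal C$,
$$\int\nabla u_j\cdot\nabla(p_j\varphi)=\int p_j\nabla u_j\cdot\nabla\varphi-\int u_j\nabla p_j\cdot\nabla\varphi+\int\nabla p_j\cdot\nabla(u_j\varphi).$$
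The first integral on the right tends to $\int\nabla u\cdot\nabla\varphi$, and the second tends to $0$. Off the needles we have $-\Delta p_j=V1_{G_j}$, and $u_j$ vanishes on the needles. So the third integral equals $\int V1_{G_j}u_j\varphi$ plus the integral of $u_j\varphi\,\partial_rp_j$ over the mouth. On the mouth $u_j$ converges strongly in $L^2$ and $\nabla p_j\rightharpoonup0$. The third integral therefore tends to $\int Vu\varphi$, which proves (16).

### Step 4: conclusion

Suppose that no $\mathcal O_j$ has a resonance in $\mathcal D$. Applying the resolvent to the source corresponding to $\bar w_0$ gives $w_j(s)\in\mathcal H$, holomorphic on $\mathcal D$ and vanishing on $\mathcal O_j$, such that
$$\mathfrak b^0_s(w_j(s),\phi)=(\bar w_0,\phi)\quad\text{for all }\phi\in\mathcal H\text{ vanishing on }\mathcal O_j .$$
By (14), Gårding's inequality gives $\|w_j(s)\|_{H^1}=O(1+\|w_j(s)\|_{\mathcal C})$, uniformly in $j$ and $s$.

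The norms $\|w_j(s)\|_{\mathcal C}$ are uniformly bounded on $\partial\mathcal D$. Otherwise normalization, Rellich's theorem and (16) would produce a nonzero kernel element of $\mathfrak b_s$ for some $s\in\partial\mathcal D$.

By the maximum principle, $w_j(s_0)$ is bounded. By (16), a weak limit $w$ satisfies $\mathfrak b_{s_0}(w,\phi)=(\bar w_0,\phi)$ for all $\phi\in\mathcal H$. The form is complex symmetric, so
$$\|w_0\|_{\mathcal C}^2=\mathfrak b_{s_0}(w,\bar w_0)=\mathfrak b_{s_0}(w_0,\bar w)=0,$$
a contradiction. Thus some $\mathcal O_j$ has a resonance in $\mathcal D$, and its gap is at most $g+\varepsilon$. ∎

## 7. Proof of Corollary 4

A Euclidean obstacle bounded by a smooth radial graph about $o$ is nontrapping. Indeed, along a unit-speed generalized ray $(x-o)\cdot\dot x$ increases at rate at least $1$, and it jumps upwards at reflections. A nontrapping obstacle in $\mathbb R^3$ has only finitely many resonances in each horizontal strip ([Me], [DZ, §4.6]). Its gap, if finite, is therefore attained.

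Let $\mathcal O\subset\mathbb B(0,1)$ be convex with gap $1$. Let $\mathbb B(o,\rho)$ be the smallest ball containing it, so that $\rho\le1$. The centre $o$ lies in the convex hull of the contact points, hence in $\mathcal O$. It is an interior point. Otherwise a supporting plane at $o$ would contain a contact point, at which the smooth body $\mathcal O$ would have two supporting planes.

Theorem 1 gives $1\ge1/\rho$, so $\rho=1$ and some resonance attains equality. Hence $\mathcal O$ is the unit ball.

For the second statement, Theorems 1 and 3 give a nontrapping star-shaped $\mathcal O\subset\mathbb B(0,1)$ with gap $\Gamma\in(\frac12,1)$. The dilated obstacle $\Gamma\mathcal O$ has gap $1$ and lies in $\mathbb B(0,\Gamma)$, so it is not the unit ball. ∎
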